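\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,mathtools,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\full}{\mathrm{full}}

\begin{document}

\begin{center}
{\LARGE Classification of Markov Potentials by the Pressure\\[2mm] and the Good Finitary Conjecture}
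\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip.8cm
\begin{quote}
{\small \textbf{Abstract.}
A Markov potential on a Markov shift can be encoded in many ways by a potential on the generalized full shift over $\N$. For a potential of finite type, each encoding has a length-type phase transition whose critical curve is the graph of the Gurevich pressure. We prove the converse. Two potentials of finite type have a common encoding if and only if they have the same pressure function and the lengths and Birkhoff sums of their periodic orbits generate the same group. The class of finite type contains all Markov potentials on finite alphabets, and the eventually periodic potentials on the renewal and pair renewal shifts. A common encoding gives a single magic word isomorphism which matches the equilibrium measures at all temperatures, with coding lengths having exponential tails. As a consequence we prove the good finitary conjecture: the invariants $\beta$, $\Delta$ and $c\Delta$ classify mixing finite state Markov chains up to finitary isomorphism with finite expected coding length.}
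\end{quote}

\tableofcontents

\section*{Introduction}

Thermodynamic formalism attaches to a potential on a Markov shift a pressure function, equilibrium measures and conformal measures. On countable alphabets the theory goes back to B. Gurevich \cite{Gur} and was developed by O. Sarig \cite{Sar} and by R. D. Mauldin and M. Urba\'nski \cite{MU}. R. Bissacot, R. Exel, R. Frausino and T. Raszeja \cite{BEFR} carried it over to the generalized shifts $X_A=\Sigma_A\cup Y_A$ of \cite{EL}, where $Y_A$ consists of finite words. They found a \emph{length-type phase transition}, at which the measure passes from $\Sigma_A$ to $Y_A$, and they showed that, under compactness hypotheses, the sign of the pressure governs the existence of conformal measures on $Y_A$. Using the loop spaces of \cite{JKL}, they also saw that potentials on different shifts can describe the same system: cutting the sequences of the renewal shift into loops encodes a potential on that shift by one on the full shift over $\N$, see \cite[Section 6.4]{BEFR}.

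These facts lead to an inverse problem. Every Markov potential can be cut into loops in many ways, and the phase diagrams of all these encodings are read from the pressure. Does the phase diagram determine the system? More precisely, if two potentials on two different shifts have the same pressure function, can they be encoded by one and the same potential on the full shift?

On finite alphabets this is a form of an old question about Markov chains. Recall that two mixing Markov chains with finitely many states can be isomorphic in several senses:
\begin{itemize}
\item as measure preserving systems. The entropy is a complete invariant, by N. Friedman and D. Ornstein \cite{FO};
\item by a \emph{finitary} isomorphism, for which each symbol of one chain is almost surely determined by a finite window of the other. The entropy is still complete, by M. Keane and M. Smorodinsky \cite{KS};
\item by a finitary isomorphism with \emph{finite expected coding length}, or by the more restrictive \emph{magic word isomorphisms}. Here W. Parry \cite{Par} discovered that the entropy is not enough.
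\end{itemize}
For finite expected coding length three invariants were found by 1984: a group $\Delta$ by W. Krieger \cite{Kr}, a coset $c\Delta$ by W. Parry and K. Schmidt \cite{PS}, and the $\beta$-function of S. Tuncel \cite{Tun}, whose invariance is due to K. Schmidt \cite{Sch}. The $\beta$-function is the exponential of the pressure function. The assertion that these three invariants are complete is known as the \emph{good finitary conjecture}, see M. Boyle's list of open problems \cite{Boy}.

The closest results known to us are the following. The case of measures of maximal entropy follows from the theorem of R. Adler and B. Marcus \cite{AM}. It was extended to strongly positive recurrent countable Markov shifts by M. Boyle, J. Buzzi and R. G\'omez \cite{BBG1}, who also studied the transport of potentials by their codes \cite{BBG2}. R. Mouat and S. Tuncel \cite{MoT} constructed the isomorphism under an additional condition, and left open whether the invariants imply that condition. R. G\'omez \cite{Gom} described magic word isomorphisms through operations on matrices of power series. In the opposite direction, B. Marcus and S. Tuncel \cite{MT91} disproved the analogous conjecture for finite equivalence by block codes, using invariants carried by the faces of the weight-per-symbol polytope. We are not aware of an earlier proof of the good finitary conjecture.

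In this paper we solve the inverse problem for potentials \emph{of finite type}. These are all Markov potentials on finite alphabets, and those potentials on countable alphabets whose first returns can be modelled by a finite graph. Let $\Lambda_F$ be the subgroup of $\Z\times\R$ generated by the pairs (period, Birkhoff sum) of the periodic orbits. Our main result, Theorem \ref{thm:main}, says that \emph{two potentials $F_1,F_2$ of finite type have a common encoding if and only if}
\[
\Lambda_{F_1}=\Lambda_{F_2}\qquad\text{\emph{and}}\qquad P_G(\beta F_1)=P_G(\beta F_2)\quad\text{\emph{for all }}\beta\in\R .
\]
A common encoding is a magic word isomorphism between the equilibrium measures, the same map for every $\beta$. The good finitary conjecture follows (Theorem \ref{thm:gfc}).

The proof uses markers, as in \cite{KS,AJR}. If $Z_j$ is the generating series of the loops at a vertex of the $j$-th graph, it is enough to find sets of non-overlapping loops whose generating series $\phi_j$ satisfy $Z_1\phi_1=Z_2\phi_2$. We allow these sets to be infinite, and we take for $\phi_j$ a monomial times the zeta function of the periodic orbits which the other graph has in excess. The comparison of periodic orbit counts is an idea of \cite{BBG1}, where there is a single variable. With a potential there are several variables, as in \cite{MT90,MT91}, and the coefficients must be controlled up to the faces of the polytope, where the spectral gap closes. The new point is that near the faces all the relevant quantities degenerate at most polynomially in one parameter $\delta$. The gap is at least a fixed power of $\delta$. Avoiding a suitable long word costs an arbitrarily high power of $\delta$ in pressure, and multiplying by a suitable monomial gains an arbitrarily high power. Hence the excess orbits always fit.

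Section \ref{sec:prelim} fixes the notation and recalls the invariants of Markov chains. In Section \ref{sec:enc} we define encodings, describe their length-type phase transition and turn a common encoding into an isomorphism. Section \ref{sec:surface} introduces the critical surface and the parameter $\delta$. In Section \ref{sec:zeta} we estimate the excess of periodic orbits, and in Section \ref{sec:markers} we realize it by markers. The classification is in Section \ref{sec:class}, together with an example showing that the hypothesis of finite type cannot be dropped. A counting lemma is proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Markov potentials}

A \emph{graph} is a finite or countable set $E$ of directed edges on a vertex set $V$, with a chosen base vertex $a\in V$. The edge $e$ goes from $i(e)$ to $t(e)$, and multiple edges are allowed. All our graphs are strongly connected and do not consist of a single cycle. We write $\widehat\Sigma_E$ for the shift of bi-infinite paths. An irreducible $0$-$1$ matrix $A$ defines a graph whose edges are the pairs $(u,v)$ with $A(u,v)=1$, and then $\widehat\Sigma_E$ is the two-sided version of $\Sigma_A$.

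A \emph{Markov potential} is a function $F:E\to\R$. A potential depending on finitely many coordinates takes this form in a higher block presentation. The \emph{weight} of a path $\gamma=e_1\cdots e_n$ is
\[
\wt(\gamma)=\big(n,\,F(e_1)+\dots+F(e_n)\big)=(|\gamma|,F(\gamma))\in\Z\times\R .
\]
We denote by $|\lambda|$ the first coordinate of $\lambda\in\Z\times\R$. The \emph{weight group} $\Lambda_F$ is the group generated by the weights of the closed paths.

A \emph{loop} is a path from $a$ to $a$, possibly empty. A \emph{letter} is a non-empty loop which does not visit $a$ in between. The set $\cF$ of letters has at least two elements, and the loops form the free monoid $\cF^*$. The weight of any closed path is a difference of weights of loops, so the weights of the letters generate $\Lambda_F$.

For a set $\mathcal S$ of loops we consider the formal series $\gen{\mathcal S}=\sum_{\gamma\in\mathcal S}x^{\wt(\gamma)}$. The coefficient of $x^\lambda$ in a series $\psi$ is denoted by $\psi[\lambda]$, and inequalities between series are meant coefficientwise. We put
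\[
f=\gen{\cF},\qquad Z=\gen{\cF^*}=\sum_{n\ge0}f^n .
\]
A series with non-negative coefficients can be evaluated, in $[0,\infty]$, at any homomorphism $\lambda\mapsto x^\lambda$ from $\Lambda_F$ to $(0,\infty)$. For $\beta,s\in\R$ let $x_{\beta,s}$ be the homomorphism $(n,c)\mapsto e^{\beta c-sn}$. The \emph{Gurevich pressure} is
\[
P_G(\beta F)=\inf\{s\in\R: Z(x_{\beta,s})<\infty\}.
\]
It does not depend on $a$, and on a finite graph it is the usual topological pressure.

\subsection{Potentials of finite type}

\begin{definition}
The potential $F$ is \emph{of finite type} if there are a finite graph with a Markov potential, called a \emph{finite model}, and a weight preserving bijection between the letters of $E$ and the letters of the finite graph.
\end{definition}

A finite model has the same $f$, $Z$, weight group and pressure as $F$. Every Markov potential on a finite graph is its own finite model.

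\begin{example}
Suppose that each vertex has finitely many incoming edges, and that $V$ has a finite partition, with $\{a\}$ as a cell, such that the edges entering any two vertices of one cell are in a bijection preserving $F$ and the cell of the initial vertex. Then $F$ is of finite type. Indeed, take the cells as vertices, give each cell the incoming edges of one of its members, and read the letters backwards from $a$.

This applies to the renewal shift, the pair renewal shift and the shift of Raeburn and Szyma\'nski considered in \cite{BEFR}, for any potential which is an eventually periodic function of the first symbol. As cells we take the singletons $\{1\},\dots,\{N\}$, with $N$ large, and the residue classes of the remaining symbols modulo twice the period.
\end{example}

Let $F$ be of finite type and write $x_\beta=x_{\beta,P_G(\beta F)}$. By the Perron--Frobenius theorem in the finite model, $Z(x_\beta)=\infty$, the numbers $x_\beta^{\wt(\gamma)}$, $\gamma\in\cF$, add up to $1$, and under this distribution $|\gamma|$ has an exponential tail. The \emph{equilibrium measure} $\mu_\beta$ is the stationary probability on $\widehat\Sigma_E$ obtained by concatenating independent letters with this distribution. On a finite graph it is the usual equilibrium measure of $\beta F$. In particular, if $Q$ is a stochastic matrix and $F=\log Q$, then $\mu_1$ is the stationary Markov chain of $Q$.

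\subsection{Finitary isomorphisms}

Let $\Phi$ be an isomorphism between two shifts endowed with invariant probabilities. The \emph{coding length} of $\Phi$ at a point $\xi$ is the least $n$ such that the coordinate $0$ of $\Phi$ is almost everywhere constant on the cylinder defined by $\xi_{-n}\cdots\xi_n$. We say that $\Phi$ has \emph{finite expected coding length} if the coding lengths of both $\Phi$ and $\Phi^{-1}$ are integrable.

A path $W$ of positive measure is a \emph{magic word} for $\Phi$ if, almost surely, whenever a block $WvW$ occurs in $\xi$, the symbols of $\Phi(\xi)$ on the coordinates occupied by $vW$ depend only on $v$. If both $\Phi$ and $\Phi^{-1}$ have a magic word, $\Phi$ is a \emph{magic word isomorphism}. The usual definition also allows a fixed offset of the coordinates, which makes no difference for our results. In a finite irreducible Markov chain the waiting time for a word has an exponential tail. Hence the coding lengths of a magic word isomorphism between such chains have exponential tails.

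Let $Q$ be a finite, irreducible and aperiodic stochastic matrix. Its \emph{$\beta$-function} $\beta_Q(t)$ is the spectral radius of the matrix obtained by raising the non-zero entries of $Q$ to the power $t$. The probability of a closed path is the product of the entries of $Q$ along it. The ratios of probabilities of two closed paths of equal length generate a multiplicative group $\Delta_Q$. The ratios for two closed paths of lengths $n+1$ and $n$ lie in one coset $c_Q\Delta_Q$. For $F=\log Q$ we have
\begin{equation}\label{eq:dictionary}
\beta_Q(t)=e^{P_G(tF)},\qquad \Lambda_F=\{(n,\log u): n\in\Z,\ u\in c_Q^{\,n}\Delta_Q\}.
\end{equation}

\begin{theorem}[\cite{Kr,PS,Sch}]\label{thm:invariants}
If two mixing finite state Markov chains are isomorphic with finite expected coding length, then they have the same $\beta$-function, the same group $\Delta$ and the same coset $c\Delta$.
\end{theorem}

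We use this theorem only for the known implication in Theorem \ref{thm:gfc}.

\section{Encodings in the generalized full shift}\label{sec:enc}

\subsection{Markers}

\begin{definition}
A \emph{marker set} is a non-empty set $\cW$ of loops, each made of at least two letters, such that two distinct occurrences of elements of $\cW$ in a path never share an edge. Its elements are called \emph{markers}. We denote by $\cL(\cW)$ the set of loops which end with a marker and contain no other occurrence of a marker.
\end{definition}

An occurrence of a loop starts and ends at visits to $a$, so it consists of whole letters. Thus being a marker set is a property of a set of words in $\cF^*$, and a bijection between letters transports marker sets and the sets $\cL(\cW)$. A non-empty subset of a marker set is a marker set. No marker is a power of a letter, so $\alpha^nW\in\cL(\cW)$ for all $\alpha\in\cF$, $W\in\cW$ and $n\ge0$. In particular $\cL(\cW)$ is countably infinite.

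The next identity is the renewal equation for non-overlapping patterns, compare \cite{GO}.

\begin{lemma}\label{lem:renewal}
For a marker set $\cW$ and $W\in\cW$,
\[
\sum_{n\ge1}\gen{\cL(\cW)}^n=Z\gen{\cW}\qquad\text{and}\qquad x^{\wt(W)}Z\le Z\gen{\cW}\le Z .
\]
\end{lemma}

\begin{proof}
No marker is a suffix of another one. Hence $Z\gen{\cW}$ is the series of the loops which end with a marker, and the inequalities follow. Cutting such a loop after each marker writes it as a product of elements of $\cL(\cW)$. Conversely, in such a product no occurrence of a marker crosses a cut, since it would overlap the marker which ends at that cut. So the factorization is unique.
\end{proof}

\subsection{The length-type phase transition}

The generalized full shift $X_\full=\Sigma_\full\cup Y_\full$ over a countably infinite alphabet consists of the infinite words $\Sigma_\full$ and the finite words $Y_\full$, including the empty one \cite{BEFR}. Let $C_\omega$ be the set of words starting with $\omega$. The shift $\sigma$ maps $C_\gamma$ onto $X_\full$ for each symbol $\gamma$. If a potential $\Psi$ has the constant value $\Psi(\gamma)$ on each $C_\gamma$, a measure $\mu$ is \emph{$e^\Psi$-conformal} when $\mu(\sigma B)=e^{\Psi(\gamma)}\mu(B)$ for all Borel sets $B\subseteq C_\gamma$.

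\begin{definition}
The \emph{encoding} of $F$ defined by a marker set $\cW$ is the generalized full shift over the alphabet $\cL(\cW)$, with the potentials
\[
\Psi_{\beta,s}(\gamma)=s|\gamma|-\beta F(\gamma),\qquad \beta,s\in\R .
\]
Two potentials $F_1,F_2$ have a \emph{common encoding} if they admit marker sets $\cW_1,\cW_2$ and a weight preserving bijection $\cL(\cW_1)\to\cL(\cW_2)$.
\end{definition}

\begin{proposition}\label{prop:length}
Let $F$ be of finite type. In any encoding of $F$ we have the following:
\begin{itemize}
\item[$(i)$] for $s>P_G(\beta F)$ there is a unique $e^{\Psi_{\beta,s}}$-conformal probability, and it lives on $Y_\full$;
\item[$(ii)$] for $s=P_G(\beta F)$ there is a unique one, and it lives on $\Sigma_\full$;
\item[$(iii)$] for $s<P_G(\beta F)$ there is none.
\end{itemize}
\end{proposition}

\begin{proof}
Put $q_\gamma=e^{-\Psi_{\beta,s}(\gamma)}$ and $q=\sum_\gamma q_\gamma=\gen{\cL(\cW)}(x_{\beta,s})$. A conformal probability must give mass $q_{\gamma_1}\cdots q_{\gamma_n}$ to $C_{\gamma_1\cdots\gamma_n}$. So it is unique, and it can exist only if $q\le1$. If $q\le1$, it is the law of the random word obtained by repeatedly adding the symbol $\gamma$ with probability $q_\gamma$, or stopping with probability $1-q$. This word is almost surely finite if $q<1$, and infinite if $q=1$.

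By Lemma \ref{lem:renewal}, $q<1$ if and only if $Z(x_{\beta,s})<\infty$, that is, if and only if $s>P_G(\beta F)$. By monotone convergence $q=1$ at $s=P_G(\beta F)$, and hence $q>1$ for smaller $s$.
\end{proof}

\subsection{Common encodings are isomorphisms}

\begin{proposition}\label{prop:iso}
Suppose that $F_1$ and $F_2$ have a common encoding.
\begin{itemize}
\item[$(i)$] $\Lambda_{F_1}=\Lambda_{F_2}$ and $P_G(\beta F_1)=P_G(\beta F_2)$ for all $\beta$.
\item[$(ii)$] If both are of finite type, there is a shift commuting Borel bijection $\Phi$ between invariant subsets of $\widehat\Sigma_{E_1}$ and $\widehat\Sigma_{E_2}$ which is, for every $\beta\in\R$, a magic word isomorphism between the equilibrium measures $\mu_{1,\beta}$ and $\mu_{2,\beta}$. The coding lengths of $\Phi$ and $\Phi^{-1}$ have exponential tails.
\end{itemize}
\end{proposition}

\begin{proof}
$(i)$ By Lemma \ref{lem:renewal}, $Z_1\gen{\cW_1}=Z_2\gen{\cW_2}$. This series converges at $x_{\beta,s}$ if and only if $Z_j$ does, so the pressures agree. Its support contains $\wt(W)$ and $\wt(vW)$ for every marker $W\in\cW_j$ and every loop $v$ of $E_j$, so it generates $\Lambda_{F_j}$.

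$(ii)$ Let $X_j$ be the set of bi-infinite paths in which markers occur infinitely often in both directions. It has full measure for $\mu_{j,\beta}$. Cutting after each marker divides a point of $X_j$ into pieces belonging to $\cL(\cW_j)$. As in Lemma \ref{lem:renewal}, every bi-infinite concatenation of elements of $\cL(\cW_j)$ is divided back into the same pieces. Replacing each piece by its image under the bijection, which has the same length, defines a shift commuting Borel bijection $\Phi:X_1\to X_2$.

Let $W\in\cW_1$. In a block $WvW$, any marker which ends inside $vW$ is contained in $vW$. So the pieces filling $vW$ depend only on $v$, and $W$ is a magic word. The same holds for $\Phi^{-1}$.

Let $c_j$ be the $\mu_{j,\beta}$-probability that a marker ends at time $0$. This event depends only on the past and forces a visit to $a_j$. Hence the probability that it occurs and is followed by the pieces $\gamma_1,\dots,\gamma_n$ equals $c_j\prod_l x_\beta^{\wt(\gamma_l)}$. By Kac's formula, $1/c_j=\sum_{\gamma\in\cL(\cW_j)}|\gamma|\,x_\beta^{\wt(\gamma)}$, so $c_1=c_2$. These events and their shifts determine the measures, and therefore $\Phi$ carries $\mu_{1,\beta}$ to $\mu_{2,\beta}$.

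Finally, the coding length is at most the distance needed to see a complete copy of $W$ on each side of the origin. This distance has the same law as in the finite model, so it has an exponential tail.
\end{proof}

\section{The critical surface}\label{sec:surface}

In this section and the next two, all graphs are finite.

\subsection{One graph}\label{subsec:one}

The group $\Lambda=\Lambda_F$ is free abelian of finite rank. Choose a basis $b_0,\dots,b_d$ with $|b_0|=\ell>0$ and $|b_1|=\dots=|b_d|=0$. A \emph{character} is a homomorphism $\lambda\mapsto x^\lambda$ from $\Lambda$ to $\C^*$. We use the coordinates $x=(z,y)$, where $z=x^{b_0}$ and $y=(x^{b_1},\dots,x^{b_d})$. The series of any set of loops belongs to $\Z[y^{\pm1}][[z]]$. For $t\in\R$, let $e^tx$ be the character $\lambda\mapsto e^{t|\lambda|}x^\lambda$, which has the same $y$ as $x$. Real linear combinations of weights are always formed in $\Lambda\otimes\R\cong\R^{d+1}$, not in $\R^2$.

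For each vertex $v$ fix a path $\pi_v$ from $a$ to $v$, and put $\lambda_e=\wt(\pi_{i(e)}e)-\wt(\pi_{t(e)})$. Then $\lambda_e\in\Lambda$, and the sum of the $\lambda_e$ along a closed path is its weight. Define the matrix
\[
M(x)_{uv}=\sum_{i(e)=u,\ t(e)=v}x^{\lambda_e},
\]
and, for a positive character $x$, let $\rho(x)$ be its spectral radius. The \emph{critical surface} is
\[
S=\{x\text{ positive}:\rho(x)=1\}.
\]
We recall some standard consequences of the Perron--Frobenius theorem and of the determinant formula for zeta functions, see \cite{LM}.

\begin{itemize}
\item[(S1)] We have $\rho(e^tx)=e^t\rho(x)$. Thus $S$ is the graph $z=r(y)$ of a positive real analytic function on $(0,\infty)^d$. The pressure $P_G(\beta F)$ is the unique $s$ with $x_{\beta,s}\in S$.

\item[(S2)] Let $D=\det(I-M)$, and let $D'$ be the same determinant with the vertex $a$ deleted. Both belong to $\Z[y^{\pm1}][z]$ and equal $1$ at $z=0$. The number $r(y)$ is the smallest positive zero of $D(\cdot,y)$. Moreover,
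\[
Z=\frac{D'}{D}=\prod_{\gamma}\big(1-x^{\wt(\gamma)}\big)^{-1},
\]
where $\gamma$ runs over the primitive periodic orbits which visit $a$.

\item[(S3)] If $x$ is positive and $\rho(x)\le1$, then $f$ converges in a neighborhood of $x$ and $f(x)\le1$, with equality exactly when $x\in S$.

\item[(S4)] If $x\in S$ and $h$ is a positive vector with $M(x)h=h$, the numbers $p_e(x)=x^{\lambda_e}h_{t(e)}/h_{i(e)}$ are the transition probabilities of a Markov chain on the graph. Their product along a closed path $\gamma$ is $x^{\wt(\gamma)}$. We put $\eps(x)=\min_ep_e(x)$. Since some vertex emits two edges, $\eps(x)\le1/2$.
\end{itemize}

\subsection{Two graphs}\label{subsec:two}

From here to the end of Section \ref{sec:markers} we fix two finite graphs $E_1,E_2$ with potentials satisfying
\[
\Lambda_{F_1}=\Lambda_{F_2}=\Lambda\qquad\text{and}\qquad P_G(\beta F_1)=P_G(\beta F_2)\quad\text{for all }\beta\in\R .
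\]
The objects attached to $E_j$ carry the index $j$. The passage from one variable to several in the next lemma is familiar from the work of Marcus and Tuncel \cite{MT90,MT91}.

\begin{lemma}\label{lem:surface}
The two critical surfaces coincide.
\end{lemma}

\begin{proof}
Write $b_k=(0,s_k)$ for $1\le k\le d$, so the $s_k$ are rationally independent. By (S1), the function $g=r_1-r_2$ vanishes on the curve $y(\beta)=(e^{\beta s_1},\dots,e^{\beta s_d})$. The real analytic functions on $(0,\infty)^d$ form an integral domain, and by (S2) the functions $r_1,r_2$, and hence $g$, are algebraic over $\R(y)$. If $g\neq0$, there is a relation $A_0+A_1g+\dots+A_ng^n=0$ with polynomials $A_k$ and $A_0\ne0$. Then $A_0(y(\beta))=0$ for all $\beta$. This is impossible, since $A_0(y(\beta))$ is a non-trivial linear combination of distinct exponential functions.
\end{proof}

We denote the common surface by $S$ and the common function by $r$. If $d\geq1$, then $S$ is not compact, and all our estimates have to be uniform on it. Fix a closed path of $E_1$ which uses every edge, let $\lambda_*$ be its weight, and define
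\[
\delta=\delta(x)=x^{\lambda_*},\qquad x\in S .
\]
By (S4), $0<\delta\le\eps_1\le1/2$. In particular, any constant is bounded by a power of $1/\delta$.

\begin{lemma}\label{lem:delta}
The following hold on $S$, for $j=1,2$, with constants independent of $x$.
\begin{itemize}
\item[$(i)$] For each $\lambda\in\Lambda$ there is $K$ with $\delta^K\le x^\lambda\le\delta^{-K}$. Hence the sets $\{x\in S:\delta(x)\ge c\}$, $c>0$, are compact.
\item[$(ii)$] There is $K$ with $\delta^K\le\eps_j$ and $\eps_j^K\le\delta$.
\item[$(iii)$] There is $K$ such that $x^{\wt(\gamma)}\le\exp(-\delta^K|\gamma|)$ for every closed path $\gamma$ of $E_j$.
\end{itemize}
\end{lemma}

\begin{proof}
A closed path of $E_j$ satisfies $\eps_j^{|\gamma|}\le x^{\wt(\gamma)}\le1$. Every $\lambda\in\Lambda$ is an integer combination of such weights, so $\eps_j^K\le x^\lambda\le\eps_j^{-K}$ for some $K$ depending on $\lambda$. For $j=1$ this gives the inequalities in $(i)$, and applying them to $b_1,\dots,b_d$ gives the compactness. For $\lambda=\lambda_*$ it gives $\eps_j^K\le\delta$. If $\lambda$ is the weight of a closed path using every edge of $E_j$, then $\eps_j\ge x^\lambda$, and $(i)$ completes the proof of $(ii)$.

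Each simple cycle of $E_j$ passes through a vertex which emits two edges, so it contains an edge with $p_e\le1-\eps_j$. The edges of a closed path $\gamma$ split into at least $|\gamma|/|V_j|$ simple cycles. Thus $x^{\wt(\gamma)}\le\exp(-\eps_j|\gamma|/|V_j|)$, and $(iii)$ follows from $(ii)$.
\end{proof}

\section{The excess of periodic orbits}\label{sec:zeta}

\begin{definition}
A series $\psi\in\Z[y^{\pm1}][[z]]$ with non-negative coefficients is \emph{subcritical} if there is $K\geq 1$ such that
\begin{equation}\label{eq:subcritical}
\psi[\lambda]\,x^\lambda\le\delta(x)^{-K}\exp\big(-\delta(x)^K|\lambda|\big)\qquad\text{for all }x\in S\text{ and }\lambda\in\Lambda .
\end{equation}
\end{definition}

We will show that $Z_1/Z_2$ is a quotient of two subcritical series. For $|\lambda|>0$, let $N_j(\lambda)$ be the number of closed paths of $E_j$ which have weight $\lambda$ and visit $a_j$. Here a closed path has a specified starting point, which may be any vertex. By (S2),
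\begin{equation}\label{eq:logZ}
\log Z_j=\sum_{\lambda}\frac{N_j(\lambda)}{|\lambda|}\,x^\lambda .
\end{equation}

\begin{lemma}\label{lem:gap}
There are $C$ and $K$ such that, for all $x\in S$ and $\lambda\in\Lambda$ with $|\lambda|>0$,
\[
|N_1(\lambda)-N_2(\lambda)|\,x^\lambda\le C\exp(-\delta^K|\lambda|).
\]
\end{lemma}

\begin{proof}
Consider the rational function
\[
u=\frac{Z_1}{Z_2}=\frac{1-f_2}{1-f_1}=\frac{D_1'D_2}{D_1D_2'}
\]
and the set of complex characters $\Omega=\{(z,y):0<|z|\le r(|y_1|,\dots,|y_d|)\}$.

\emph{Claim: $u$ is holomorphic and non-zero near each point of $\Omega$.} Let $x\in\Omega$ and let $x^+$ be the positive character $\lambda\mapsto|x^\lambda|$. By (S3), $f_j$ is holomorphic near $x$ and $|f_j(x)|\le f_j(x^+)\le1$. If $f_j(x)=1$, then $x^+\in S$ and $x^{\wt(\gamma)}>0$ for every letter $\gamma$ of $E_j$. These weights generate $\Lambda$, so $x=x^+\in S$. Thus we only have to consider $x\in S$. At such a point $f_j=1$ and $\partial f_j/\partial z>0$. So, near $x$, the function $1-f_j$ is a non-vanishing holomorphic function times $z-\varphi_j(y)$, with $\varphi_j$ holomorphic. Both $\varphi_1$ and $\varphi_2$ equal $r$ for real $y$. Hence they coincide, and the claim is proved.

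Cancel common factors in $\C[y^{\pm1}][z]$ to write $u=R_1/R_2$ with $R_1,R_2$ coprime. They divide polynomials which equal $1$ at $z=0$, so we may normalize $R_1(0,y)=R_2(0,y)=1$. They have no zeros in $\Omega$. Otherwise, by the claim, $R_1$ and $R_2$ would have the same zeros near some point of $\Omega$ at which they vanish. One of them would then vanish on a non-empty open piece of an irreducible component of the zero set of the other, and they would have a common factor.

Let $N\ge1$ bound the degree of $R_1R_2$ in $z$. For $y\in(\C^*)^d$ write $R_1R_2=\prod_{l=1}^N(1-\zeta_l(y)z)$, where some $\zeta_l(y)$ may be zero. For positive $y$ define
\[
g(y)=r(y)\max\big\{|\zeta_l(y')|: 1\le l\le N,\ |y'_k|=y_k\text{ for all }k\big\}.
\]
The $\zeta_l$ are the roots of a monic polynomial, so $g$ is continuous. It is semialgebraic by (S2) and the Tarski--Seidenberg theorem. As $R_1R_2$ has no zeros in $\Omega$ and the maximum is taken over a compact torus, $g<1$.

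A continuous semialgebraic function on a closed semialgebraic subset of $\R^n$ is bounded by a polynomial \cite[Proposition 2.6.2]{BCR}. We apply this to $1/(1-g)$, identifying $(0,\infty)^d$ with the closed set of the points $(y,y^{-1})\in\R^{2d}$. Together with Lemma \ref{lem:delta} $(i)$, this gives $K_0$ such that
\[
g(y)\le1-\delta(x)^{K_0}\qquad\text{for }x=(r(y),y)\in S .
\]

The coefficient of $z^m$ in $\log u$ is a Laurent polynomial in $y$, whose value at $y'$ has the form $\frac1m\sum_l\pm\zeta_l(y')^m$. On the torus $|y'_k|=y_k$ its modulus is at most $\frac Nm(g(y)/r(y))^m$. By Cauchy's estimate on this torus and \eqref{eq:logZ}, for $|\lambda|=m\ell$,
\[
\frac{|N_1(\lambda)-N_2(\lambda)|}{|\lambda|}\,x^\lambda\le\frac Nm\,g(y)^m\le\frac Nm\exp\big(-\delta^{K_0}|\lambda|/\ell\big).
\]
The lemma follows.
\end{proof}

\begin{proposition}\label{prop:excess}
There are subcritical series $\psi_1,\psi_2$, with constant term $1$, such that $Z_1\psi_1=Z_2\psi_2$.
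\end{proposition}

\begin{proof}
Let $O_j(\lambda)$ be the number of primitive periodic orbits of $E_j$ which have weight $\lambda$ and visit $a_j$. Writing $n^+=\max(n,0)$, define
\[
\psi_1=\prod_\lambda(1-x^\lambda)^{-(O_2(\lambda)-O_1(\lambda))^+},\qquad
\psi_2=\prod_\lambda(1-x^\lambda)^{-(O_1(\lambda)-O_2(\lambda))^+}.
\]
These series have non-negative integer coefficients and constant term $1$. By (S2), both $Z_1\psi_1$ and $Z_2\psi_2$ are the product with exponents $-\max(O_1,O_2)$. By symmetry it remains to prove that $\psi_1$ is subcritical.

For each $\lambda$ select $(O_2(\lambda)-O_1(\lambda))^+$ of the orbits counted by $O_2(\lambda)$. Then $\log\psi_1=\sum_\lambda B(\lambda)x^\lambda/|\lambda|$, where $B(\lambda)$ is the number of closed paths of weight $\lambda$ which run one or more times around a selected orbit. For $x\in S$ put
\[
B_n(x)=\sum_{|\lambda|=n}B(\lambda)\,x^\lambda .
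\]
We bound $B_n$ in two ways. First, since $\rho_2(x)=1$,
\begin{equation}\label{eq:trivial}
B_n(x)\le\tr M_2(x)^n\le|V_2| .
\end{equation}

Second, let $N_j^\circ(\lambda)=N_j(\lambda)-|\lambda|O_j(\lambda)$ be the number of closed paths counted by $N_j(\lambda)$ which are proper powers. Then
\[
B(\lambda)\le|\lambda|\,(O_2(\lambda)-O_1(\lambda))^++N_2^\circ(\lambda)\le|N_1(\lambda)-N_2(\lambda)|+N_1^\circ(\lambda)+N_2^\circ(\lambda).
\]
If $\gamma^k$ has length $n$ and $k\ge2$, Lemma \ref{lem:delta} $(iii)$ gives $x^{k\wt(\gamma)}\le x^{\wt(\gamma)}\exp(-\delta^Kn/2)$. Summing over $\gamma$ and $k$, and using $\tr M_j(x)^{n/k}\le|V_j|$, we get
\[
\sum_{|\lambda|=n}N_j^\circ(\lambda)\,x^\lambda\le n\,|V_j|\exp(-\delta^Kn/2).
\]
The closed paths of length $n$ in $E_j$ have at most $(n+1)^{|E_j|}$ different weights. With Lemma \ref{lem:gap}, we conclude that there are $C$ and $K_1\geq1$ such that
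\begin{equation}\label{eq:decay}
B_n(x)\le Cn^Ce^{-\eta n},\qquad\text{where }\eta=\delta(x)^{K_1}\le\tfrac12 .
\end{equation}

Now we evaluate $\log\psi_1$ at the character $e^{\eta^2}x$. We use \eqref{eq:trivial} for $n\le\eta^{-2}$. For $n>\eta^{-2}$ we use \eqref{eq:decay} and the inequalities $(\eta-\eta^2)n\ge\eta n/2\ge\sqrt n/2$. This gives
\[
\log\psi_1(e^{\eta^2}x)=\sum_{n\ge1}\frac{B_n(x)\,e^{\eta^2n}}n\le e\,|V_2|\sum_{n\le\eta^{-2}}\frac1n+C\sum_{n\ge1}n^Ce^{-\sqrt n/2}\le K_2\log\frac1\delta ,
\]
with $K_2$ independent of $x$. Hence $\psi_1(e^{\eta^2}x)\le\delta^{-K_2}$. All the terms of this sum are non-negative, so
\[
\psi_1[\lambda]\,x^\lambda\exp(\delta^{2K_1}|\lambda|)\le\delta^{-K_2}
\]
for every $\lambda$. This is \eqref{eq:subcritical} with $K=\max(2K_1,K_2)$.
\end{proof}

\begin{remark}
Both bounds for $B_n$ are needed. The estimate \eqref{eq:decay} alone would bound $\log\psi_1$, and not $\psi_1$, by a power of $1/\delta$.
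\end{remark}

\section{Markers with prescribed weights}\label{sec:markers}

In this section $E$ is either of the graphs $E_1,E_2$, and we drop the index. We first construct a marker set which has almost the full pressure at every point of $S$. The words $W,W'$ below are of the kind used in Gilbert's synchronizing codes \cite{Gil}.

\begin{lemma}\label{lem:large}
For every sufficiently large $k$ there are a marker set $\cN$ in $E$, an element $\kappa_0\in\Lambda$ with $|\kappa_0|>0$, and a finite graph $\widetilde E$ with a Markov potential, such that:
\begin{itemize}
\item[$(i)$] the weight group of $\widetilde E$ is $\Lambda$;
\item[$(ii)$] $\gen{\cN}\ge x^{\kappa_0}\widetilde Z$;
\item[$(iii)$] $1-\eps(x)^k\le\widetilde\rho(x)\le1$ for all $x\in S$.
\end{itemize}
Here $\widetilde Z$ and $\widetilde\rho$ are the loop series and the spectral radius of $\widetilde E$.
\end{lemma}

\begin{proof}
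Fix two different letters $\alpha$ and $\tau$. For each edge $e$ fix a simple cycle $c_e$ which starts with $e$. Choose a loop $T$ of at least two letters, which starts and ends with the letter $\tau$ and contains the path $c_e^{\,k+1}$ for every edge $e$. Let $\cA$ be the set of loops which do not contain $T$. Fix $m>|T|$ and put
\[
W=\alpha^m\tau\alpha T,\qquad W'=\alpha^m\tau\tau T,\qquad \cN=\{WvW':v\in\cA\},\qquad\kappa_0=\wt(WW').
\]

\emph{Claim: $\cN$ is a marker set.} The words $W$ and $W'$ are different and have the same number of letters. Both end with $\tau$ and contain $\alpha^m$ only at the beginning. A non-empty prefix with at most $m$ letters ends with $\alpha$, and a longer prefix starts with $\alpha^m$. So no non-empty proper suffix of $W$ or $W'$ is a prefix of either, and $\{W,W'\}$ is a marker set.

Consider an occurrence of $WvW'\in\cN$ in a path. An occurrence of $W$ or $W'$ which meets it cannot lie inside $v$, because $v$ does not contain $T$. So it meets one of the two ends, and therefore coincides with that end. Now suppose that two occurrences of elements of $\cN$ share an edge. The initial $W$ of one of them meets the other, so they start at the same place. The final $W'$ of the shorter one meets the longer one, so they also end at the same place. The claim is proved.

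\emph{The graph $\widetilde E$.} Let $q=|\alpha^m|>|T|$. Consider the higher block graph whose vertices and edges are the paths of $E$, of lengths $q$ and $q+1$ respectively, which do not contain $T$. Label each of its edges by the last edge of the corresponding path, and give it the potential of its label. Let $\widetilde E$ be the strongly connected component of the base vertex $\widetilde a=\alpha^m$.

A loop of $\widetilde E$ is determined by its label. The labels which arise are the loops $v$ of $E$ such that $\alpha^mv$ ends with $\alpha^m$ and does not contain $T$. They all belong to $\cA$, which proves $(ii)$. It also gives $\widetilde Z\le Z$, and so $\widetilde\rho\le1$ on $S$. Since $T$ starts and ends with $\tau$, the loop $v\alpha^m$ is such a label for every $v\in\cA$, including $v=\tau$ and the empty loop. In particular $\widetilde E$ is not a single cycle, and its weight group contains the weights of $\cA$. As $|T|>k$, the set $\cA$ contains all loops of length at most $k$, and these generate $\Lambda$ when $k$ is large. This proves $(i)$.

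\emph{The lower bound in $(iii)$.} Fix $x\in S$ and an edge $e$ with $p_e(x)=\eps(x)=\eps$. Run the Markov chain of (S4) from $a$ in the following way: each vertex has its own independent sequence of outgoing edges, and each departure from a vertex uses the next term of its sequence. For $0\le l<n$ consider the event that the terms $l+1,\dots,l+k$ of the sequence at $i(e)$ are not all equal to $e$. Each of these events has probability $1-\eps^k$, and each is decreasing in the independent indicator variables of the occurrences of $e$. By Harris' inequality \cite{Har}, their intersection has probability at least $(1-\eps^k)^n$.

On this intersection, complete the first $n$ steps of the chain to a loop by a shortest path to $a$. That path leaves $i(e)$ at most once. So the loop does not have $k+1$ consecutive departures from $i(e)$ along $e$. Hence it does not contain $c_e^{\,k+1}$, and it belongs to $\cA$. Different initial paths give different loops, and the completion has probability at least $\eps^{|V|}$. Therefore
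\[
\sum_{v\in\cA,\ n\le|v|\le n+|V|}x^{\wt(v)}\ \ge\ \eps^{|V|}(1-\eps^k)^n\qquad\text{for all }n .
\]
Since each $v\alpha^m$ is the label of a loop of $\widetilde E$, letting $n\to\infty$ gives $\widetilde\rho(x)\ge1-\eps^k$.
\end{proof}

\begin{proposition}\label{prop:markers}
Let $\psi\neq0$ be a subcritical series. For every sufficiently large integer $L$ there is a marker set $\cW$ in $E$ with $\gen{\cW}=x^{L\lambda_*}\psi$.
\end{proposition}

\begin{proof}
Let $K$ be as in \eqref{eq:subcritical}. We choose $k$ first and $L$ last. By Lemma \ref{lem:delta} $(ii)$ and $\eps\le1/2$, we can fix $k$ so large that Lemma \ref{lem:large} applies and
\begin{equation}\label{eq:choice}
2\eps(x)^k\le\min\Big\{\frac{\delta(x)^K}2,\ \frac{\log2}{2|\lambda_*|}\Big\}\qquad\text{for all }x\in S .
\end{equation}
By (S1), the critical surface $\widetilde S$ of $\widetilde E$ consists of the characters
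\[
\widetilde x=e^{t(x)}x,\qquad x\in S,\qquad\text{where }\ 0\le t(x)=-\log\widetilde\rho(x)\le2\eps(x)^k .
\]
Let $\kappa_1\in\Lambda$ and $C$ be given by the counting Lemma \ref{lem:count} for $\widetilde E$, and put $\kappa=\kappa_0+\kappa_1$. By Lemma \ref{lem:delta} $(i)$ there is $K_1$ with $x^{-\kappa}\le\delta^{-K_1}$ on $S$. Since $(n+2)^Ce^{-\theta n/2}\le C'\theta^{-C}$ for $0<\theta\le1$ and $n\ge0$, with $C'$ depending only on $C$, there is also $K_2$ with
\begin{equation}\label{eq:poly}
(n+2)^C\exp(-\delta^Kn/2)\le\delta^{-K_2}\qquad\text{for all }n\ge0\text{ and }x\in S .
\end{equation}
Put $K_3=K+K_1+K_2$. Let $L$ be so large that
\begin{equation}\label{eq:L}
L>K_3,\qquad L|\lambda_*|>|\kappa|,\qquad 2^{K_3-L/2}\,(L|\lambda_*|+1)^C\le1 .
\end{equation}

Take any $\lambda$ with $\psi[\lambda]\ge1$, and let $\lambda'=\lambda+L\lambda_*-\kappa$. Then $0<|\lambda'|\le|\lambda|+L|\lambda_*|$. By \eqref{eq:choice}, for every $x\in S$,
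\[
\widetilde x^{\,\lambda'}=e^{t(x)|\lambda'|}\,x^\lambda\,\delta^L\,x^{-\kappa}\le\exp(\delta^K|\lambda|/2)\,2^{L/2}\,x^\lambda\,\delta^{L-K_1}.
\]
Combining this with \eqref{eq:subcritical}, we get
\begin{equation}\label{eq:key}
\psi[\lambda]\,\widetilde x^{\,\lambda'}\le2^{L/2}\,\delta^{L-K-K_1}\exp(-\delta^K|\lambda|/2).
\end{equation}
The right hand side tends to $0$ with $\delta$. By Lemma \ref{lem:delta} $(i)$, the positive function $\widetilde x\mapsto\widetilde x^{\,\lambda'}$ therefore attains a maximum on $\widetilde S$. From now on $\widetilde x$ is a point of maximum and $\delta=\delta(x)$ is the corresponding value. By Lemma \ref{lem:large} $(ii)$ and Lemma \ref{lem:count},
\[
\gen{\cN}[\lambda+L\lambda_*]\ \ge\ \widetilde Z[\lambda'+\kappa_1]\ \ge\ \widetilde x^{\,-\lambda'}\,(|\lambda'|+2)^{-C}.
\]
We have $|\lambda'|+2\le(|\lambda|+2)(L|\lambda_*|+1)$. So \eqref{eq:key}, \eqref{eq:poly}, \eqref{eq:L} and $\delta\le1/2$ give
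\[
\frac{\psi[\lambda]}{\gen{\cN}[\lambda+L\lambda_*]}\le2^{L/2}\,\delta^{L-K_3}\,(L|\lambda_*|+1)^C\le2^{K_3-L/2}\,(L|\lambda_*|+1)^C\le1 .
\]
Thus $x^{L\lambda_*}\psi\le\gen{\cN}$. To obtain $\cW$, select $\psi[\lambda]$ elements of $\cN$ of weight $\lambda+L\lambda_*$ for each $\lambda$.
\end{proof}

\section{The classification}\label{sec:class}

\begin{theorem}\label{thm:main}
Let $F_1$ and $F_2$ be Markov potentials of finite type, on finite or countable graphs. The following are equivalent:
\begin{itemize}
\item[$(i)$] $\Lambda_{F_1}=\Lambda_{F_2}$ and $P_G(\beta F_1)=P_G(\beta F_2)$ for all $\beta\in\R$;
\item[$(ii)$] $F_1$ and $F_2$ have a common encoding.
\end{itemize}
In this case there is a single map which is, for every $\beta\in\R$, a magic word isomorphism between the equilibrium measures of $\beta F_1$ and $\beta F_2$. The coding lengths of this map and of its inverse have exponential tails.
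\end{theorem}

\begin{proof}
The implication $(ii)\Rightarrow(i)$ and the last assertions are Proposition \ref{prop:iso}. Assume $(i)$. A weight preserving bijection of letters transports marker sets and their encodings. So we may replace both graphs by finite models, and we are in the situation of Subsection \ref{subsec:two}.

Let $\psi_1,\psi_2$ be given by Proposition \ref{prop:excess}. Apply Proposition \ref{prop:markers} to $\psi_1$ in $E_1$ and to $\psi_2$ in $E_2$, with the same large $L$. We obtain marker sets with $\gen{\cW_j}=x^{L\lambda_*}\psi_j$, and hence $Z_1\gen{\cW_1}=Z_2\gen{\cW_2}$. By Lemma \ref{lem:renewal}, in the ring $\Z[y^{\pm1}][[z]]$ we have
\[
\gen{\cL(\cW_j)}=1-\big(1+Z_j\gen{\cW_j}\big)^{-1},
\]
and this does not depend on $j$. So $\cL(\cW_1)$ and $\cL(\cW_2)$ have the same number of elements of each weight.
\end{proof}

In view of Proposition \ref{prop:length}, the theorem says that the length-type phase diagram and the weight group determine a potential of finite type up to the choice of encoding.

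\begin{theorem}[Good finitary conjecture]\label{thm:gfc}
Let $Q_1,Q_2$ be finite, irreducible and aperiodic stochastic matrices, each with at least two states. For their stationary Markov chains the following are equivalent:
\begin{itemize}
\item[$(i)$] $\beta_{Q_1}=\beta_{Q_2}$, $\Delta_{Q_1}=\Delta_{Q_2}$ and $c_{Q_1}\Delta_{Q_1}=c_{Q_2}\Delta_{Q_2}$;
\item[$(ii)$] there is a magic word isomorphism between them;
\item[$(iii)$] there is a finitary isomorphism between them such that its coding length and that of its inverse have exponential tails;
\item[$(iv)$] there is a finitary isomorphism between them with finite expected coding length.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{eq:dictionary}, condition $(i)$ is condition $(i)$ of Theorem \ref{thm:main} for the potentials $F_j=\log Q_j$. That theorem, with $\beta=1$, gives $(ii)$. The implications $(ii)\Rightarrow(iii)\Rightarrow(iv)$ are immediate, and $(iv)\Rightarrow(i)$ is Theorem \ref{thm:invariants}.
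\end{proof}

\begin{corollary}
For mixing finite state Markov chains with rational transition probabilities, isomorphism with finite expected coding length is decidable.
\end{corollary}

\begin{proof}
Factoring into primes, we see both weight groups as subgroups of one group $\Z^n$, generated by the weights of the simple cycles. So we can test whether they are equal and, if they are, compute a basis $b_0,\dots,b_d$. By (S1) and Lemma \ref{lem:surface}, the pressure functions then agree if and only if $r_1=r_2$. By (S2) this is a first order statement about the reals with integer coefficients, which is decidable by Tarski's theorem.
\end{proof}

On infinite alphabets some hypothesis such as finite type is necessary, because the behaviour on the critical curve is a further invariant.

\begin{example}\label{ex:transient}
Take a tree with root $1$ and $n_k=\lceil4^k/(k+1)^2\rceil$ vertices at depth $k\ge1$. Direct its edges towards the root, and add an edge from $1$ to every vertex, including $1$ itself. Let $F=0$. The letters at $1$ have the series $f(z)=z+\sum_{k\geq1}n_kz^{k+1}$. Its radius of convergence is $1/4$, and
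\[
f(1/4)\le\tfrac14\big(\pi^2/6+1/3\big)<1 .
\]
So the weight group is $\Z\times\{0\}$ and the pressure is constantly $\log4$, exactly as for the zero potential on the full shift on four symbols. But $Z(1/4)$ is finite here and infinite for the full shift. By Lemma \ref{lem:renewal} the two potentials have no common encoding.

The matrix $A$ of this graph has a row of ones, and its columns converge to the column whose only non-zero entry is in that row. So $X_A$ is compact and $s$-compact in the sense of \cite{BEFR}, and $Y_A$ consists of the empty word and the admissible words ending in $1$. The sum of $e^{-\beta|\omega|}$ over these words $\omega$ is $Z(e^{-\beta})$, which is finite at the Gurevich entropy $\beta=\log4$. Hence the gauge potential has a conformal probability living on $Y_A$ at this critical value. This answers in the negative the fourth of the final questions of \cite{BEFR}.
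\end{example}

\section{Concluding remarks}

For potentials of finite type, the pressure function and the weight group determine the system up to a code with magic words, at all temperatures simultaneously. In particular, finite expected coding length between finite Markov chains can always be improved to exponential tails. The invariants which the faces of the weight-per-symbol polytope provide for block codes impose no further restriction on these isomorphisms.

Our results on countable alphabets are obtained through finite models, and they leave the following questions open.
\begin{itemize}
\item[$1.$] What is a complete invariant for general Markov potentials on countable Markov shifts? Lemma \ref{lem:renewal} and Proposition \ref{prop:iso} $(i)$ hold for all of them, but Example \ref{ex:transient} shows that more than the pressure is involved. A first test case is the potential $\log x_0-\log(x_0+1)$ on the renewal shift, whose phase transition is described in \cite{BEFR}.
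\item[$2.$] Our proof gives no useful bound on the length of the magic words. How does the best expected coding length grow with the size of the two chains?
\item[$3.$] The finiteness of the model is used for the polynomial gap in Lemma \ref{lem:gap} and for the counting of loops. Are there natural larger classes of potentials, for instance among those with algebraic first return series, in which both estimates survive?
\end{itemize}

\section{Appendix: counting loops of a given weight}

Let $E$ be any finite graph with a Markov potential, with the notation of Subsection \ref{subsec:one}. The exponential growth rate of the number of closed paths of a given weight per symbol was studied in \cite{MT90}. We need a lower bound with only a polynomial loss, uniformly on the critical surface.

\begin{lemma}\label{lem:count}
There are $\kappa\in\Lambda$, with $|\kappa|>0$, and $C>0$ with the following property. If $\lambda\in\Lambda$, $|\lambda|>0$, and the function $x\mapsto x^\lambda$ attains its maximum on $S$ at the point $x$, then
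\[
Z[\lambda+\kappa]\ge x^{-\lambda}\,(|\lambda|+2)^{-C}.
\]
\end{lemma}

\begin{proof}
For $\nu\in[0,\infty)^E$ put $\nu(v)=\sum_{i(e)=v}\nu_e$ and
\[
H(\nu)=\sum_e\nu_e\log\frac{\nu(i(e))}{\nu_e}.
\]
The function $H$ is non-decreasing in each coordinate, since $\partial H/\partial\nu_e=\log(\nu(i(e))/\nu_e)\ge0$. We call $\nu$ a \emph{circulation} if $\nu(v)=\sum_{t(e)=v}\nu_e$ for all $v$. Its weight is $\sum_e\nu_e\lambda_e\in\Lambda\otimes\R$, and the length of this weight is $\sum_e\nu_e$.

\emph{Step 1: a real circulation.} Let $\nu^x$ be the stationary distribution on edges of the Markov chain (S4) at $x$. It is a circulation of total mass $1$. By the formula for the derivative of a simple eigenvalue, the gradient of $\log\rho$ at $x$, in logarithmic coordinates, is $\sum_e\nu^x_e\lambda_e$. By Lagrange's condition, $\lambda$ is a multiple of this vector. Comparing lengths, we see that $\nu=|\lambda|\nu^x$ has weight $\lambda$. The terms involving $h$ cancel in a sum over a circulation, so
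\[
H(\nu)=-\sum_e\nu_e\log p_e(x)=-\log x^\lambda .
\]

\emph{Step 2: rounding.} Write $\nu=\sum_ct_c\,c$ with $t_c\ge0$, where $c$ runs over the finite set of simple cycles, regarded as circulations. The element
\[
\sum_c\lceil t_c\rceil\wt(c)-\lambda=\sum_c(\lceil t_c\rceil-t_c)\wt(c)
\]
belongs to the lattice $\Lambda$ and to a fixed bounded subset of $\Lambda\otimes\R$. So it lies in a finite set which does not depend on $\lambda$. The weights of the simple cycles generate $\Lambda$. Hence there is an integer $R$, independent of $\lambda$, such that this element equals $\sum_cg_c\wt(c)$ with integers $|g_c|<R$. Put $\kappa=R\sum_c\wt(c)$ and
\[
N=\sum_c\big(\lceil t_c\rceil+R-g_c\big)\,c .
\]
Then $N$ is an integer circulation of weight $\lambda+\kappa$. Every edge lies on a simple cycle, so $N_e\ge\nu_e+1$ for all $e$.

\emph{Step 3: counting.} We use the classical construction of Eulerian circuits \cite{AB}. For each $v\ne a$ let $e_v$ be the first edge of a shortest path from $v$ to $a$. Give each vertex a list of its outgoing edges, in which $e$ appears $N_e$ times, such that the list of each $v\neq a$ ends with $e_v$. Start at $a$, and always leave a vertex by the next unused entry of its list.

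Since $N$ is a circulation, the walk can stop only at $a$. When it stops, all the entries leaving or entering $a$ have been used. If all the entries entering $t(e_v)$ have been used, then so has the last entry of the list of $v$, and hence so have all the entries leaving or entering $v$. By induction on the distance to $a$, the walk uses every entry. It is therefore a loop of weight $\lambda+\kappa$, and different systems of lists give different loops.

Let $N'$ be obtained from $N$ by subtracting $1$ at each edge $e_v$, so that $N'\ge\nu$. The number of systems of lists is $\prod_v\big(N'(v)!/\prod_{i(e)=v}N'_e!\big)$. By the standard lower bound for multinomial coefficients \cite[Theorem 11.1.3]{CT}, it is at least
\[
(|\lambda|+|\kappa|+1)^{-|E|}\,e^{H(N')}\ \ge\ (|\lambda|+|\kappa|+1)^{-|E|}\,e^{H(\nu)}=(|\lambda|+|\kappa|+1)^{-|E|}\,x^{-\lambda}.
\]
This gives the statement for a suitable $C$.
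\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} T. van Aardenne-Ehrenfest and N. G. de Bruijn, \emph{Circuits and trees in oriented linear graphs}, Simon Stevin \textbf{28} (1951), 203--217.

\bibitem{AM} R. L. Adler and B. Marcus, \emph{Topological entropy and equivalence of dynamical systems}, Mem. Amer. Math. Soc. \textbf{20} (1979), no. 219.

\bibitem{AJR} M. A. Akcoglu, A. del Junco and M. Rahe, \emph{Finitary codes between Markov processes}, Z. Wahrsch. Verw. Gebiete \textbf{47} (1979), 305--314.

\bibitem{BEFR} R. Bissacot, R. Exel, R. Frausino and T. Raszeja, \emph{Thermodynamic formalism for generalized Markov shifts on infinitely many states}, arXiv:1808.00765.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Boy} M. Boyle, \emph{Open problems in symbolic dynamics}, Contemp. Math. \textbf{469} (2008), 69--118.

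\bibitem{BBG1} M. Boyle, J. Buzzi and R. G\'omez, \emph{Almost isomorphism for countable state Markov shifts}, J. Reine Angew. Math. \textbf{592} (2006), 23--47.

\bibitem{BBG2} M. Boyle, J. Buzzi and R. G\'omez, \emph{Good potentials for almost isomorphism of countable state Markov shifts}, Stoch. Dyn. \textbf{7} (2007), 1--15.

\bibitem{CT} T. M. Cover and J. A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

\bibitem{EL} R. Exel and M. Laca, \emph{Cuntz--Krieger algebras for infinite matrices}, J. Reine Angew. Math. \textbf{512} (1999), 119--172.

\bibitem{FO} N. A. Friedman and D. S. Ornstein, \emph{On isomorphism of weak Bernoulli transformations}, Adv. Math. \textbf{5} (1970), 365--394.

\bibitem{Gil} E. N. Gilbert, \emph{Synchronization of binary messages}, IRE Trans. Inform. Theory \textbf{6} (1960), 470--477.

\bibitem{Gom} R. G\'omez, \emph{Positive $K$-theory for finitary isomorphisms of Markov chains}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 1485--1504.

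\bibitem{GO} L. J. Guibas and A. M. Odlyzko, \emph{String overlaps, pattern matching, and nontransitive games}, J. Combin. Theory Ser. A \textbf{30} (1981), 183--208.

\bibitem{Gur} B. M. Gurevich, \emph{Topological entropy of a countable Markov chain}, Dokl. Akad. Nauk SSSR \textbf{187} (1969), 715--718.

\bibitem{Har} T. E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 13--20.

\bibitem{JKL} J. Jaerisch, M. Kesseb\"ohmer and S. Lamei, \emph{Induced topological pressure for countable state Markov shifts}, Stoch. Dyn. \textbf{14} (2014), 1350016.

\bibitem{KS} M. Keane and M. Smorodinsky, \emph{Finitary isomorphisms of irreducible Markov shifts}, Israel J. Math. \textbf{34} (1979), 281--286.

\bibitem{Kr} W. Krieger, \emph{On the finitary isomorphisms of Markov shifts that have finite expected coding time}, Z. Wahrsch. Verw. Gebiete \textbf{65} (1983), 323--328.

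\bibitem{LM} D. Lind and B. Marcus, \emph{An Introduction to Symbolic Dynamics and Coding}, Cambridge University Press, 1995.

\bibitem{MT90} B. Marcus and S. Tuncel, \emph{Entropy at a weight-per-symbol and embeddings of Markov chains}, Invent. Math. \textbf{102} (1990), 235--266.

\bibitem{MT91} B. Marcus and S. Tuncel, \emph{The weight-per-symbol polytope and scaffolds of invariants associated with Markov chains}, Ergodic Theory Dynam. Systems \textbf{11} (1991), 129--180.

\bibitem{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph Directed Markov Systems}, Cambridge University Press, 2003.

\bibitem{MoT} R. Mouat and S. Tuncel, \emph{Constructing finitary isomorphisms with finite expected coding times}, Israel J. Math. \textbf{132} (2002), 359--372.

\bibitem{Par} W. Parry, \emph{Finitary isomorphisms with finite expected code lengths}, Bull. London Math. Soc. \textbf{11} (1979), 170--176.

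\bibitem{PS} W. Parry and K. Schmidt, \emph{Natural coefficients and invariants for Markov-shifts}, Invent. Math. \textbf{76} (1984), 15--32.

\bibitem{Sar} O. Sarig, \emph{Thermodynamic formalism for countable Markov shifts}, Ergodic Theory Dynam. Systems \textbf{19} (1999), 1565--1593.

\bibitem{Sch} K. Schmidt, \emph{Invariants for finitary isomorphisms with finite expected code lengths}, Invent. Math. \textbf{76} (1984), 33--40.

\bibitem{Tun} S. Tuncel, \emph{Conditional pressure and coding}, Israel J. Math. \textbf{39} (1981), 101--112.

\end{thebibliography}

\end{document}
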